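\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=3.2cm,right=3.2cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{enumitem}
\usepackage[citecolor=blue,colorlinks=true]{hyperref}
\setenumerate{label={\rm (\alph{*})}}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Div}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\ep}{\varepsilon}
\newcommand{\bu}{\mathbf u}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bS}{\mathbf S}
\newcommand{\bT}{\mathbf T}
\newcommand{\bI}{\mathbf I}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bphi}{\boldsymbol\varphi}
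\newcommand{\bpsi}{\boldsymbol\psi}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dx}{\,\mathrm dx}
\newcommand{\dxt}{\,\mathrm dx\,\mathrm dt}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}

\begin{document}

\title[Heat-conducting perfect gases]{Heat-conducting perfect gases with density-dependent bulk viscosity: global weak solutions in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Navier--Stokes--Fourier system for a perfect gas, $p=R\vr\vt$, in a bounded three-dimensional domain with no-slip and thermally insulating walls. The equation of state contains neither a cold pressure nor a radiation term. The shear viscosity is constant, the bulk viscosity grows like $\vr^\beta$ at large densities and the heat conductivity grows like $\vt^b$ at large temperatures. We prove that global weak solutions exist for data of arbitrary size, possibly containing vacuum, provided $\beta\geq2$ and $b>\frac13$. They conserve the total energy.
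\end{abstract}

\subjclass[2020]{35Q30, 76N10, 35D30}
\keywords{Navier--Stokes--Fourier system, perfect gas, density-dependent viscosity, weak solution, effective viscous flux}
\maketitle

\section{Introduction}

Under ordinary conditions the pressure of a gas is proportional to the product of its density and its temperature, and its specific heat is constant. This is the perfect gas, the standard model of aerodynamics. Its motion in a container $\Omega\subset\R^3$ is described by the balance laws for mass, momentum and thermal energy,
\begin{align}\label{eq:NSF}
\left\{\begin{aligned}
\partial_t\vr+\Div(\vr\bu)&=0,\\
\partial_t(\vr\bu)+\Div(\vr\bu\otimes\bu)+\nabla p&=\Div\bS,\\
\partial_t(\vr\vt)+\Div(\vr\vt\bu)-\Div(\kappa(\vt)\nabla\vt)&=\bS:\nabla\bu-p\Div\bu,
\end{aligned}\right.
\end{align}
in $Q=(0,T)\times\Omega$. The unknowns are the density $\vr$, the velocity $\bu$ and the temperature $\vt$, whose unit is chosen such that the specific heat equals one. Pressure and viscous stress are given by
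\begin{align}\label{eq:law}
p=R\vr\vt,\qquad \bS=\mu\big(\nabla\bu+\nabla\bu^T-\tfrac23\Div\bu\,\bI\big)+\eta\Div\bu\,\bI,
\end{align}
with gas constant $R>0$, shear viscosity $\mu$ and bulk viscosity $\eta$. On the walls we impose
\begin{align}\label{eq:bc}
\bu=0,\qquad \partial_{\mathbf n}\vt=0.
\end{align}

Global solutions are known in one space dimension \cite{KS}, close to an equilibrium \cite{MN} and for data of small energy \cite{Ho,HL2}. Whether a three-dimensional perfect gas admits global weak solutions for large data is an old question, see \cite[Chapter 8]{Li}. There are two obstacles.
\begin{itemize}
\item Energy and entropy control the density only in $L\log L$. This does not prevent concentrations in $\vr\bu\otimes\bu$.
\item The work $p\Div\bu$ is not controlled. Hence there is no a priori bound for the viscous heating $\bS:\nabla\bu$.
\end{itemize}
The existing large-data theories for Newtonian fluids avoid them by changing the equation of state. Feireisl \cite{Fe} adds a cold pressure $\vr^\gamma$ which dominates the density dependence of the thermal pressure. Feireisl and Novotn\'y \cite{FN} use a pressure which behaves like $\vr^{5/3}$ at large densities, together with radiation. Bresch and Desjardins \cite{BD} consider viscosities that degenerate at vacuum and obey an algebraic relation, and they add a cold pressure which is singular at vacuum. Feireisl and Vasseur \cite{FV} study Brenner's model, in which the balance laws themselves contain a diffusion of mass. For barotropic flows, $p=\vr^\gamma$, the range $\gamma>\frac32$ of \cite{Li,FNP} has very recently been extended to $\gamma>\frac43$ in \cite{HPZ} and to $\gamma>\frac98$ in \cite{LZ}. This still excludes a pressure which is linear in the density. For non-uniqueness results we refer to \cite{NU}.

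In this paper we keep the balance laws \eqref{eq:NSF}, the perfect gas law and a constant shear viscosity, and we let the bulk viscosity grow with the density. The model case is
\begin{align}\label{eq:model}
\eta(\vr)=\eta_0+\eta_1\vr^2,\qquad \kappa(\vt)=\kappa_0\sqrt{1+\vt},\qquad \eta_0\geq0,\quad\eta_1,\kappa_0>0.
\end{align}
Both exponents occur in the kinetic theory of hard spheres: the conductivity grows like $\sqrt\vt$, and the leading term of Enskog's bulk viscosity is quadratic in the density \cite[Chapter 16]{CC}. Bulk viscosities of the form $\vr^\beta$ were used by Vaigant and Kazhikhov \cite{VK} to obtain global smooth barotropic flows in two dimensions, see also \cite{HL1}.

Our main result, Theorem \ref{thm:main}, is the existence of a global weak solution to \eqref{eq:NSF}--\eqref{eq:bc} for a class of coefficients containing \eqref{eq:model}. There is no restriction on the size of the data or on $R$. To the best of our knowledge, it is the first such theorem for \eqref{eq:NSF}--\eqref{eq:law} in three dimensions with a constant shear viscosity. The case of a bulk viscosity which is constant for \emph{all} densities is not covered and remains open.

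The a priori estimates start from the observation that the dissipation controls $\vr\Div\bu$ in $L^2$. So the work of the pressure can be estimated by the temperature alone, and the thermal energy equation closes the estimate if $\kappa$ grows faster than $\vt^{1/3}$. The price is paid in the compactness of the density. Since the viscosity oscillates together with $\vr$, the identity of Lions \cite{Li} for the effective viscous flux no longer has a sign. We show instead that the flux is uncorrelated with \emph{every} bounded function of the density, even in the presence of artificial diffusion. For this we combine the commutator form of Lions' argument with a truncation as in \cite{BM}. It follows that oscillations grow at a rate which is integrable in space-time, and this suffices to exclude them. The principle behind the last step is due to Bresch and Jabin \cite{BJ}; we implement it by a renormalisation in place of their transported weights.

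Section \ref{sec:framework} contains the assumptions and the results. In Section \ref{sec:galerkin} we construct approximate solutions and estimate them. The limit passage in the equations for mass and momentum is carried out in Section \ref{sec:density}, and the one in the thermal energy equation in Section \ref{sec:temp}.

\section{Framework and Main Results}\label{sec:framework}

\subsection{Function Space Setup}
Throughout, $\Omega\subset\R^3$ is a bounded domain with smooth boundary and $0<T<\infty$. We abbreviate $L^r(0,T;L^q(\Omega))$ by $L^rL^q$, and similarly for Sobolev spaces. The mean value of $f$ over $\Omega$ is $(f)_\Omega$, and $\mathbf a\otimes\mathbf b:\nabla\bphi=\sum_{i,j}a_ib_j\partial_j\varphi_i$. We need three known tools. The first is the Bogovski\u{\i} operator, see \cite{GHH}.

\begin{lemma}\label{lem:bog}
There is a linear operator $\mathcal B$ on functions of mean zero such that $\Div\mathcal Bf=f$ and $\|\mathcal Bf\|_{W^{1,q}_0}\leq c_q\|f\|_{L^q}$ for $1<q<\infty$. It extends to the functionals $\Div\mathbf g:\varphi\mapsto-\int_\Omega\mathbf g\cdot\nabla\varphi\dx$ on $W^{1,2}(\Omega)$, and $\|\mathcal B\Div\mathbf g\|_{L^2}\leq c\|\mathbf g\|_{L^2}$.
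\end{lemma}

We call a sequence $(g_n)$ \emph{$x$-equicontinuous} in $L^q(Q)$ if, after extension by zero,
\[
\sup_n\|g_n(\cdot,\cdot+\xi)-g_n\|_{L^q}\to0\qquad\text{as }\xi\to0 .
\]
Bounded sequences in $L^qW^{1,q}$ and strongly convergent sequences in $L^q(Q)$ have this property. The next statement is contained in \cite[Lemma 5.1]{Li}.

\begin{lemma}\label{lem:prod}
Let $(q,q')=(2,2)$ or $(q,q')=(\infty,1)$. Suppose that $f_n\rightharpoonup^* f$ in $L^q(Q)$ and $g_n\rightharpoonup g$ in $L^{q'}(Q)$. If $(\partial_tf_n)$ is bounded in $L^1W^{-m,2}$ for some $m$ and $(g_n)$ is $x$-equicontinuous in $L^{q'}(Q)$, then $f_ng_n\to fg$ in the sense of distributions.
\end{lemma}

The third tool is the chain rule of DiPerna and Lions \cite{DL}.

\begin{lemma}\label{lem:DL}
Let $I$ be a bounded interval, $\bu\in L^2(I;W^{1,2}(\R^3))$, $r,y\in L^2(I\times\R^3)$ and $g\in L^1(I\times\R^3)$. Suppose that $r,y\geq0$ and
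\[
\partial_tr+\Div(r\bu)=0,\qquad \partial_ty+\Div(y\bu)\leq g .
\]
If $\Gamma\in C^1([0,\infty)^2)$ has a bounded gradient and $\Gamma_y\geq0$, then $\Gamma=\Gamma(r,y)$ satisfies
\[
\partial_t\Gamma+\Div(\Gamma\bu)\leq\Gamma_y\,g+(\Gamma-r\Gamma_r-y\Gamma_y)\Div\bu ,
\]
with equality if $\Gamma$ does not depend on $y$.
\end{lemma}

Indeed, after mollification in $x$ both relations hold up to errors which tend to zero in $L^1$, by \cite[Lemma II.1]{DL}. The singular part of the time derivative of the mollified $y$ is non-positive, so that the chain rule for functions of bounded variation gives the inequality.

\subsection{Constitutive Setup}
Let $R,\mu>0$ be constants. We suppose that $\eta,\kappa\in C^2([0,\infty))$, $\eta\geq0$, and that for some $c_0,c_1>0$ and all $s\geq0$
\begin{align}
c_0s^\beta-c_1\leq\eta(s)\leq c_1(1+s^\beta),\qquad 0\leq s\eta'(s)&\leq c_1(1+s^\beta),&&\beta\geq2,\label{eq:eta}\\
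c_0(1+s)^b\leq\kappa(s)&\leq c_1(1+s)^b,&&b>\tfrac13.\label{eq:kappa}
\end{align}
We set
\[
\nu(s)=\tfrac43\mu+\eta(s),\qquad K(s)=\int_0^s\kappa(r)\dd r .
\]
Note that $\nu(s)$ is comparable to $1+s^\beta$. The initial data are measurable functions $\vr_0\geq0$, $\bu_0$ and $\vt_0>0$ with
\begin{align}\label{eq:data}
\int_\Omega\vr_0\dx>0,\qquad\int_\Omega\Big(\vr_0^{\beta+1}+\vr_0|\bu_0|^2+\vr_0\vt_0+\vr_0|\log\vt_0|\Big)\dx<\infty .
\end{align}

\subsection{Weak solutions}
We use the formulation of \cite{Fe}, where the solutions are called variational. The thermal energy balance is imposed as an inequality and is complemented by the balance of the total energy. We require the latter as an equality.

\begin{definition}[Weak solution]\label{def:weak}
A triple $(\vr,\bu,\vt)$ with $\vr,\vt\geq0$ is a \emph{weak solution} to \eqref{eq:NSF}--\eqref{eq:bc} with data $(\vr_0,\bu_0,\vt_0)$ if the following holds.
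\begin{enumerate}
\item We have $\vr\in L^\infty L^{\beta+1}$, $\bu\in L^2W^{1,2}_0$, $\vr\vt\in L^2L^{6/5}$, and the functions $K(\vt)$, $\bS:\nabla\bu$ and $p\Div\bu$ belong to $L^1(Q)$.
\item For all $\varphi\in C_c^\infty([0,T)\times\R^3)$
\[
\int_Q\vr\,(\partial_t\varphi+\bu\cdot\nabla\varphi)\dxt+\int_\Omega\vr_0\varphi(0)\dx=0 .
\]
\item For all $\bphi\in C_c^\infty([0,T)\times\Omega;\R^3)$
\[
\int_Q\Big(\vr\bu\cdot\partial_t\bphi+(\vr\bu\otimes\bu+p\bI-\bS):\nabla\bphi\Big)\dxt+\int_\Omega\vr_0\bu_0\cdot\bphi(0)\dx=0 .
\]
\item For all $\varphi\in C_c^\infty([0,T)\times\overline\Omega)$ with $\varphi\geq0$ and $\partial_{\mathbf n}\varphi=0$ on $\partial\Omega$
\begin{align*}
\int_Q\Big(\vr\vt\,(\partial_t\varphi+\bu\cdot\nabla\varphi)+K(\vt)\Delta\varphi&+(\bS:\nabla\bu-p\Div\bu)\varphi\Big)\dxt\\
&+\int_\Omega\vr_0\vt_0\varphi(0)\dx\leq0 .
\end{align*}
\item For a.e. $t\in(0,T)$
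\[
\int_\Omega\Big(\tfrac12\vr|\bu|^2+\vr\vt\Big)(t)\dx=\int_\Omega\Big(\tfrac12\vr_0|\bu_0|^2+\vr_0\vt_0\Big)\dx .
\]
\end{enumerate}
\end{definition}

A smooth weak solution which attains the data is a classical one. Indeed, subtracting the balance of kinetic energy from (e) shows that the non-negative defect in (d) has total mass zero.

\begin{theorem}[Weak solution]\label{thm:main}
Assume \eqref{eq:eta}--\eqref{eq:data}. Then, for every $T>0$, there is a weak solution to \eqref{eq:NSF}--\eqref{eq:bc} in the sense of Definition \ref{def:weak}. It satisfies $\vr\log\vt\in L^\infty L^1$. In particular, $\vt>0$ a.e. in $\{\vr>0\}$.
\end{theorem}

\begin{remark}
Two comments on the assumptions are in order.
\begin{itemize}
\item Growth of $\eta$ is needed only at infinity. Given any $\vr_*<\infty$, the bulk viscosity may be constant, or zero, on $[0,\vr_*]$.
\item The conductivity is required to grow at least quadratically in \cite{Fe} and cubically in \cite{FN}. Condition \eqref{eq:kappa} admits the hard-sphere exponent $b=\frac12$.
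\end{itemize}
\end{remark}

The solution also obeys the second law of thermodynamics where gas is present. On $\{\vr>0\}$ its temperature coincides with a function from $L^{4/3}W^{1,4/3}$, which gives a meaning to $\nabla\vt$ there.

\begin{theorem}[Entropy inequality]\label{thm:entropy}
Let $\mathsf s=\log\vt-R\log\vr$ and $L(s)=\int_1^s\kappa(r)r^{-1}\dd r$. For the solution constructed in Theorem \ref{thm:main} there is $\mathcal L\in L^1(Q)$ with $\mathcal L=L(\vt)$ a.e. in $\{\vr>0\}$ such that
\[
\partial_t(\vr\mathsf s)+\Div(\vr\mathsf s\bu)-\Delta\mathcal L\geq\mathbf 1_{\{\vr>0\}}\Big(\frac{\bS:\nabla\bu}{\vt}+\frac{\kappa(\vt)|\nabla\vt|^2}{\vt^2}\Big)\qquad\text{in }\mathcal D'(Q).
\]
\end{theorem}

\section{Galerkin approximation}\label{sec:galerkin}

Let $X_N$ be spanned by the first $N$ eigenfunctions of the Dirichlet Laplacian on $L^2(\Omega;\R^3)$. Every field in $C_c^\infty(\Omega;\R^3)$ is a $C^2(\overline\Omega)$-limit of elements of $\bigcup_NX_N$.

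Let $(P_t)$ be the Neumann heat semigroup. For $0<\ep<1$ we define
\[
\vr_{0,\ep}=P_\ep\vr_0,\qquad(\ep+\vr_{0,\ep})\vt_{0,\ep}=\ep+P_\ep(\vr_0\vt_0).
\]
These functions are smooth and positive and have vanishing normal derivatives. Since $(r,e)\mapsto r\log(r/e)$ is convex and homogeneous of degree one, Jensen's inequality gives
\begin{align}\label{eq:s0}
-\int_\Omega(\ep+\vr_{0,\ep})\log\vt_{0,\ep}\dx\leq-\int_\Omega\vr_0\log\vt_0\dx .
\end{align}
We choose $\bu_{0,\ep}\in\bigcup_NX_N$ with $\|\sqrt{\vr_{0,\ep}}\,\bu_{0,\ep}-\sqrt{\vr_0}\,\bu_0\|_{L^2}\leq\ep$, and we consider only those $N$ for which $\bu_{0,\ep}\in X_N$.

As in \cite{FV}, all quantities are transported by the mass flux
\[
\bJ=\vr\bu-\ep\nabla\vr .
\]
We look for $\vr$, $\vt$ and $\bu:[0,T]\to X_N$ with the above initial values, with $\partial_{\mathbf n}\vr=\partial_{\mathbf n}\vt=0$, and with
\begin{align}
\partial_t\vr+\Div\bJ&=0,\label{eq:g1}\\
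\ddt\int_\Omega\vr\bu\cdot\bphi\dx&=\int_\Omega(\bu\otimes\bJ+p\bI-\bS):\nabla\bphi\dx\quad\text{for all }\bphi\in X_N,\label{eq:g2}\\
\partial_t\big((\ep+\vr)\vt\big)+\Div(\vt\bJ)&=\Delta K(\vt)+\bS:\nabla\bu-p\Div\bu .\label{eq:g3}
\end{align}
Here $p$ and $\bS$ are given by \eqref{eq:law}.

This system is solved by the usual fixed point argument, cp. \cite[Section 3.4]{FN}. For given $\bu\in C([0,\tau];X_N)$, the linear equation \eqref{eq:g1} has a unique solution with $\partial_t\vr,\nabla^2\vr\in L^q$ for all $q<\infty$. It is bounded from above and away from zero in terms of $\vr_{0,\ep}$ and $\int_0^\tau\|\Div\bu\|_{L^\infty}\dd t$. Equation \eqref{eq:g3} then reads
\[
(\ep+\vr)\partial_t\vt+\bJ\cdot\nabla\vt-\Delta K(\vt)+R\vr\,\vt\Div\bu=\bS:\nabla\bu\geq0 .
\]
Spatially constant barriers confine $\vt$ to a compact subset of $(0,\infty)$. So the equation is uniformly parabolic and has a unique solution of the same regularity as $\vr$. Both $\vr$ and $\vt$ depend continuously on $\bu$, and Schauder's theorem yields a solution to \eqref{eq:g2} for a short time.

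Taking $\bphi=\bu$ in \eqref{eq:g2} and using \eqref{eq:g1} and \eqref{eq:g3}, we find
\begin{align}
\ddt\int_\Omega\tfrac12\vr|\bu|^2\dx+\int_\Omega\bS:\nabla\bu\dx&=\int_\Omega p\Div\bu\dx,\label{eq:kin}\\
\ddt\int_\Omega\Big(\tfrac12\vr|\bu|^2+(\ep+\vr)\vt\Big)\dx&=0.\label{eq:tot}
\end{align}
Moreover, integration by parts gives
\begin{align}\label{eq:coerc}
\int_\Omega\bS:\nabla\bu\dx=\int_\Omega\Big(\mu|\nabla\bu|^2+\big(\tfrac\mu3+\eta(\vr)\big)|\Div\bu|^2\Big)\dx .
\end{align}
By \eqref{eq:tot} the right-hand side of \eqref{eq:kin} is at most $c_N\|\nabla\bu\|_{L^2}$. This bounds $\bu$ in $L^2(0,\tau;X_N)$, hence $\vr$ from below, and hence $\bu$ in $L^\infty(0,\tau;X_N)$. So the solution exists on $[0,T]$.

We will use the following renormalised forms of \eqref{eq:g1} and \eqref{eq:g3}. For $f,H\in C^2(0,\infty)$, $h=H'$ and $K_h'=h\kappa$ we have
\begin{align}
&\partial_tf(\vr)+\Div(f(\vr)\bu)+\big(\vr f'(\vr)-f(\vr)\big)\Div\bu=\ep\Delta f(\vr)-\ep f''(\vr)|\nabla\vr|^2,\label{eq:ren1}\\
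&\begin{aligned}
\partial_t\big((\ep+\vr)H(\vt)\big)&+\Div(H(\vt)\bJ)-\Delta K_h(\vt)\\
&=h(\vt)(\bS:\nabla\bu-p\Div\bu)-h'(\vt)\kappa(\vt)|\nabla\vt|^2 .
\end{aligned}\label{eq:ren2}
\end{align}
Since $b>\frac13$, we can fix a number $a$ with
\begin{align}\label{eq:a}
\max\big\{\tfrac43,\,b+\tfrac13\big\}<a<b+1 .
\end{align}

\begin{theorem}\label{thm:apriori}
Let $\sigma=\min\{\vr,1\}$. With a constant $c$ independent of $\ep$ and $N$ we have
\begin{align}
\sup_{t}\int_\Omega\Big(\vr^\beta+\vr|\bu|^2+\vr\vt+\vr|\log\vt|\Big)\dx&\leq c,\label{eq:e1}\\
\int_Q\Big(|\nabla\bu|^2+\nu(\vr)|\Div\bu|^2+p|\Div\bu|+\ep\big(1+\tfrac1\vr\big)|\nabla\vr|^2\Big)\dxt&\leq c,\label{eq:e2}\\
\|(1+\vt)^{a/2}\|_{L^2W^{1,2}}+\|\log\vt\|_{L^2W^{1,2}}+\|\sigma\vt\|_{L^{a+2/3}(Q)}&\leq c.\label{eq:e3}
\end{align}
\end{theorem}

\begin{proof}
\emph{1. Energy and entropy.} Mass is conserved, and \eqref{eq:tot} bounds the energy. We use \eqref{eq:ren2} with $H=\log$ and subtract $R$ times \eqref{eq:ren1} with $f(s)=s\log s$. The terms $\vr\Div\bu$ cancel. With $\mathsf s=\log\vt-R\log\vr$ we obtain
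\begin{align}\label{eq:ent}
\begin{aligned}
\partial_t(\vr\mathsf s+\ep\log\vt)&+\Div(\vr\mathsf s\bu)-\Delta L(\vt)-\ep\Div\big((\mathsf s-R)\nabla\vr\big)\\
&\geq\frac{\bS:\nabla\bu}{\vt}+\frac{\kappa(\vt)|\nabla\vt|^2}{\vt^2}=:\Sigma .
\end{aligned}
\end{align}
We integrate and use \eqref{eq:s0}, $\log\vt\leq\vt$ and the energy bound. This gives
\[
\sup_t\int_\Omega\big(\vr|\log\vr|+\vr|\log\vt|\big)\dx+\int_Q\Sigma\dxt\leq c .
\]
So the functions $\vr(t)$ are equi-integrable, and they have a fixed positive mass. Hence there is $\delta>0$ with $|\{\vr(t)\geq2\delta\}|\geq2\delta$ for all $t$. By Chebyshev's inequality, $\vt(t)+|\log\vt(t)|\leq c$ on a subset of measure at least $\delta$. Poincar\'e's inequality therefore yields
\begin{align}\label{eq:poinc}
\|g(t)\|_{W^{1,2}}\leq c\big(1+\|\nabla g(t)\|_{L^2}\big)\qquad\text{for }g=(1+\vt)^{a/2}\text{ and }g=\log\vt .
\end{align}
This proves the bound for $\log\vt$ in \eqref{eq:e3}.

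\emph{2. The work of the pressure.} Set
\[
D=\int_Q\bS:\nabla\bu\dxt,\qquad W=\int_Qp|\Div\bu|\dxt .
\]
By \eqref{eq:kin} we have $D\leq c+W$. As $\beta\geq2$, we have $\vr^2\leq c\,\sigma^2\nu(\vr)$. Together with \eqref{eq:coerc} this implies $W\leq c\,D^{1/2}\|\sigma\vt\|_{L^2(Q)}$. Consequently,
\begin{align}\label{eq:DW}
D+W\leq c\big(1+\|\sigma\vt\|_{L^2(Q)}^2\big).
\end{align}
Next we integrate \eqref{eq:ren2} with $h(s)=(1+s)^{a-b-1}$ and $H(0)=0$. Here $0<h\leq1$, $0\leq H(s)\leq s$ and $-h'(s)\kappa(s)\geq c^{-1}(1+s)^{a-2}$. So we obtain
\[
\int_Q|\nabla(1+\vt)^{a/2}|^2\dxt\leq c(1+W).
\]
By \eqref{eq:poinc} and Sobolev's embedding, $\int_0^T\|\vt\|_{L^{3a}}^a\dd t\leq c(1+W)$. Since $\sigma\leq1$ and $\sigma\leq\vr$, H\"older's inequality gives
\[
\int_Q(\sigma\vt)^{a+\frac23}\dxt\leq\int_0^T\|\vt\|_{L^{3a}}^a\|\vr\vt\|_{L^1}^{2/3}\dd t\leq c(1+W).
\]
We insert this into \eqref{eq:DW} and arrive at
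\[
D+W\leq c(1+W)^{\frac{2}{a+2/3}} .
\]
The exponent is less than one by \eqref{eq:a}. So $D$ and $W$ are bounded, and \eqref{eq:e3} follows.

\emph{3. The density.} The choice $f(s)=s^\beta$ in \eqref{eq:ren1} gives
\[
\ddt\int_\Omega\vr^\beta\dx\leq c\int_\Omega\vr^\beta\dx+c\int_\Omega\nu(\vr)|\Div\bu|^2\dx .
\]
Gronwall's lemma completes the proof of \eqref{eq:e1}. Now $\vr\Div\bu$ and $\vr^2\Div\bu$ are bounded in $L^1(Q)$. So the choices $f(s)=s\log s$ and $f(s)=s^2$ bound the last term in \eqref{eq:e2}.
\end{proof}

\begin{corollary}\label{cor:apriori}
Uniformly in $\ep$ and $N$ we have
\begin{gather*}
\vr\bu\in L^\infty L^{4/3},\qquad\vr\bu\otimes\bu\in L^2L^{12/11},\qquad\bS\in L^2L^1,\\
\vt\in L^{4/3}L^4\cap L^{4/3}W^{1,4/3},\qquad\vr\vt\in L^{4/3}(Q)\cap L^2L^{6/5}.
\end{gather*}
\end{corollary}

\begin{proof}
The first line follows by H\"older's inequality from the bounds for $\vr$, $\sqrt\vr\,\bu$ and $\sqrt{\eta(\vr)}$ in $L^\infty L^2$ and from \eqref{eq:e2}. As $a>\frac43$, estimate \eqref{eq:e3} bounds $\vt$ in $L^{4/3}L^4$. It also bounds $|\nabla\vt|\leq c(1+\vt)^{1/3}|\nabla(1+\vt)^{a/2}|$ in $L^{4/3}(Q)$. Hence $\vr\vt$ is bounded in $L^{4/3}(Q)$, and interpolation with $L^\infty L^1$ gives the last bound.
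\end{proof}

\section{Mass and momentum}\label{sec:density}

We first let $N\to\infty$ and then $\ep\to0$. Subsequences are not relabelled.

\subsection{Higher integrability}
Fix $\ep$ and denote the solutions from Section \ref{sec:galerkin} by $(\vr^N,\bu^N,\vt^N)$. Let $g=(\vr^N)^{(\beta+1)/2}$. By \eqref{eq:ren1} with $f(s)=s^{\beta+1}$ and Young's inequality,
\[
\ddt\|g\|_{L^2}^2+2\ep\|\nabla g\|_{L^2}^2\leq c\int_\Omega\nu(\vr^N)|\Div\bu^N|^2\dx+\int_\Omega(\vr^N)^{\beta+2}\dx .
\]
The last integral is at most $\|\vr^N\|_{L^2}\|g\|_{L^4}^2\leq\ep\|\nabla g\|_{L^2}^2+c(\ep)\|g\|_{L^2}^2$. So $g$ is bounded in $L^\infty L^2\cap L^2W^{1,2}$, and $\vr^N$ is bounded in $L^\infty L^{\beta+1}\cap L^{5(\beta+1)/3}(Q)$, with constants depending on $\ep$. In particular, $\bJ^N$ is bounded in $L^2(Q)$. Since $\frac53(\beta+1)>\beta+2$, the Aubin--Lions lemma gives
\begin{align}\label{eq:convN}
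\vr^N\to\vr_\ep\ \text{in }L^{\beta+2}(Q),\qquad\bu^N\rightharpoonup\bu_\ep\ \text{in }L^2W_0^{1,2},\qquad\vt^N\rightharpoonup\vt_\ep\ \text{in }L^{4/3}W^{1,4/3}.
\end{align}
This identifies the weak limits of $\bJ^N$, $p^N$, $\sqrt{\eta(\vr^N)}\Div\bu^N$ and $\bS^N$ as the corresponding expressions in $(\vr_\ep,\bu_\ep,\vt_\ep)$. The artificial term in \eqref{eq:g2} converges as well, because
\begin{align}\label{eq:parts}
\int_\Omega\bu\otimes\nabla\vr:\nabla\bphi\dx=-\int_\Omega\vr\,(\nabla\bu:\nabla\bphi+\bu\cdot\Delta\bphi)\dx .
\end{align}
By \eqref{eq:parts} and Corollary \ref{cor:apriori}, the right-hand side of \eqref{eq:g2} is bounded in $L^2(0,T)$ for fixed $\bphi$, uniformly in $N$ and $\ep$. Hence $\vr^N\bu^N$ converges in $C_w([0,T];L^{4/3})$, and thus strongly in $L^2W^{-1,2}$. It follows that $\vr^N\bu^N\otimes\bu^N\rightharpoonup\vr_\ep\bu_\ep\otimes\bu_\ep$.

So the limit solves \eqref{eq:g1} and
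\begin{align}\label{eq:mom}
\partial_t(\vr_\ep\bu_\ep)+\Div(\bu_\ep\otimes\bJ_\ep)+\nabla p_\ep=\Div\bS_\ep
\end{align}
in the weak sense, including the initial values. By lower semicontinuity it inherits Corollary \ref{cor:apriori}, the bounds for $\vr_\ep^\beta$ and $\vr_\ep\vt_\ep$ in $L^\infty L^1$, and the bounds for $\nabla\bu_\ep$, $\sqrt{\nu(\vr_\ep)}\Div\bu_\ep$ and $\sqrt\ep\,\nabla\vr_\ep$ in $L^2(Q)$. Since $\vr_\ep\in L^2W^{1,2}$ and $\bJ_\ep\in L^2(Q)$, identity \eqref{eq:ren1} remains valid in $\mathcal D'(Q)$ for all $f\in C^2([0,\infty))$ such that $f'$ has compact support.

\begin{proposition}\label{prop:higher}
The densities $\vr_\ep$ are bounded in $L^\infty L^{\beta+1}$ uniformly in $\ep$. Consequently, $\vr_\ep\bu_\ep$ is bounded in $L^2(Q)$ and $\bS_\ep$ is bounded in $L^r(Q)$ for some $r>1$.
\end{proposition}

\begin{proof}
We drop the index $\ep$. We already know that $Y=1+\|\vr\|_{L^\infty L^{\beta+1}}$ is finite. As $\beta+1\geq3$, we have
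\begin{align}\label{eq:Y}
\|\vr\bu\|_{L^2(Q)}+\|\bJ\|_{L^2(Q)}\leq cY .
\end{align}
The function $B(s)=s\int_1^s\eta(r)r^{-1}\dd r$ is convex and satisfies $sB'-B=s\eta$. Moreover, $B+c$ is comparable to $1+s^{\beta+1}$ for a suitable $c$. We use \eqref{eq:ren1} with $f=B$ at the Galerkin level. Since $\vr^N\sqrt{\eta(\vr^N)}$ converges in $L^2(Q)$ by \eqref{eq:convN}, we obtain for a.e. $\tau$
\begin{align}\label{eq:B}
\int_\Omega B(\vr(\tau))\dx\leq c-\int_0^\tau\!\!\int_\Omega\vr\,\eta(\vr)\Div\bu\dxt .
\end{align}

Let $\bpsi=\mathcal B(\vr-(\vr)_\Omega)$, so that $\partial_t\bpsi=-\mathcal B\Div\bJ$. Lemma \ref{lem:bog} gives
\[
\|\bpsi\|_{L^\infty W^{1,2}}\leq c,\qquad\|\nabla\bpsi\|_{L^\infty L^3}+\|\partial_t\bpsi\|_{L^2(Q)}\leq cY,\qquad\nabla\bpsi\in L^{\beta+2}(Q).
\]
On the other hand, $\bu\otimes\bJ$ and $p$ belong to $L^1L^{3/2}$, and $\bS$ belongs to $L^{(\beta+2)/(\beta+1)}(Q)$. By mollification in time and density, $\bpsi$ is therefore an admissible test function in \eqref{eq:mom}. Writing $\bS=\bS_0+\eta(\vr)\Div\bu\,\bI$, we get
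\begin{align*}
\int_0^\tau\!\!\int_\Omega\vr\,\big(p-\eta(\vr)\Div\bu\big)\dxt&=\Big[\int_\Omega\vr\bu\cdot\bpsi\dx\Big]_0^\tau+\int_0^\tau\!\!\int_\Omega\bS_0:\nabla\bpsi\dxt\\
&\quad+(\vr)_\Omega\int_0^\tau\!\!\int_\Omega\big(p-\eta(\vr)\Div\bu\big)\dxt\\
&\quad-\int_0^\tau\!\!\int_\Omega\big(\vr\bu\cdot\partial_t\bpsi+\bu\otimes\bJ:\nabla\bpsi\big)\dxt .
\end{align*}
The first three terms on the right are uniformly bounded. The last one is at most $cY^2$, by \eqref{eq:Y} and the bound for $\bu$ in $L^2L^6$. Since $p\geq0$, we infer from \eqref{eq:B} that $Y^{\beta+1}\leq cY^2$. Hence $Y\leq c$. The remaining claims follow from \eqref{eq:Y} and the bound for $\sqrt{\eta(\vr)}$ in $L^{2+2/\beta}(Q)$.
\end{proof}

\subsection{The effective viscous flux}
Now let $\ep\to0$. We may assume that
\[
\vr_\ep\to\vr\ \text{in }C_w([0,T];L^{\beta+1}),\qquad\bu_\ep\rightharpoonup\bu\ \text{in }L^2W_0^{1,2},\qquad\vt_\ep\rightharpoonup\theta\ \text{in }L^{4/3}W^{1,4/3}.
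\]
As before, $\vr_\ep\bu_\ep\to\vr\bu$ in $C_w([0,T];L^{4/3})$ and $\vr_\ep\bu_\ep\otimes\bu_\ep\rightharpoonup\vr\bu\otimes\bu$. Moreover,
\begin{align}\label{eq:art}
\ep\nabla\vr_\ep\to0\ \text{in }L^2(Q),\qquad\ep\,\bu_\ep\otimes\nabla\vr_\ep\to0\ \text{in }L^1L^{3/2}.
\end{align}
In particular, Definition \ref{def:weak}(b) holds. The effective viscous flux
\[
F_\ep=\nu(\vr_\ep)\Div\bu_\ep-p_\ep
\]
is bounded in $L^r(Q)$ for some $r>1$, and we denote its weak limit by $F$. We may also assume that $(\vr_\ep)$ generates a Young measure. We write $\langle f\rangle$ for the integral of $f=f(s)$ with respect to it, which is the weak limit of $f(\vr_\ep)$.

\begin{proposition}\label{prop:flux}
For every bounded continuous $f:[0,\infty)\to\R$ we have, weakly in $L^1(Q)$,
\[
f(\vr_\ep)\bu_\ep\rightharpoonup\langle f\rangle\bu,\qquad f(\vr_\ep)\vt_\ep\rightharpoonup\langle f\rangle\theta,\qquad f(\vr_\ep)F_\ep\rightharpoonup\langle f\rangle F .
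\]
\end{proposition}

\begin{proof}
The sequences $\bu_\ep$, $\vt_\ep$ and $F_\ep$ are equi-integrable, and $|\{\vr_\ep>M\}|\leq c/M$. So it suffices to prove convergence in $\mathcal D'(Q)$, and we may assume that $f$ is smooth and $f'$ has compact support. By \eqref{eq:ren1}, $\partial_tf(\vr_\ep)$ is then bounded in $L^1W^{-2,2}$. The first two claims follow from Lemma \ref{lem:prod}.

For the third claim fix $\chi\in C_c^\infty(Q)$, and choose $\zeta\in C_c^\infty(\Omega)$ with $\zeta\chi=\chi$.

\emph{1. A transport equation.} Let $\Delta^{-1}$ be the Newtonian potential on $\R^3$ and $\mathcal R=(\mathcal R_{ij})=\nabla^2\Delta^{-1}$. We set
\[
\phi_\ep=\Delta^{-1}\Div(\zeta\vr_\ep\bu_\ep),\qquad\phi=\Delta^{-1}\Div(\zeta\vr\bu),\qquad z_\ep=\phi_\ep-\phi .
\]
Then $z_\ep\to0$ in $L^2(Q)$, and $\nabla z_\ep$ is bounded in $L^2(Q)$ by Proposition \ref{prop:higher}. Equation \eqref{eq:mom} can be written as $\partial_t(\vr_\ep\bu_\ep)=\Div\bT_\ep$, where
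\[
\bT_\ep=F_\ep\bI+\mu(\nabla\bu_\ep-\nabla\bu_\ep^T)-\vr_\ep\bu_\ep\otimes\bu_\ep+\ep\,\bu_\ep\otimes\nabla\vr_\ep .
\]
Since $\mathcal R$ is symmetric and its trace is the identity, we obtain
\[
\partial_t\phi_\ep=\zeta F_\ep-\mathcal R:(\zeta\vr_\ep\bu_\ep\otimes\bu_\ep)+E_\ep,
\]
where
\[
E_\ep=\ep\,\mathcal R:(\zeta\bu_\ep\otimes\nabla\vr_\ep)-\Delta^{-1}\Div(\bT_\ep\nabla\zeta).
\]
By \eqref{eq:art}, $E_\ep$ is the sum of a sequence which tends to zero in $L^1(Q)$ and a sequence which is bounded in $L^rW^{1,r}$ for some $r>1$. In particular, $\partial_t\phi_\ep$ is weakly precompact in $L^1(Q)$, and so $\partial_t\phi\in L^1(Q)$. We arrive at
\begin{align}\label{eq:z}
\partial_tz_\ep+\bu_\ep\cdot\nabla z_\ep=\zeta F_\ep+G_\ep,\qquad G_\ep=C_\ep+E_\ep-\partial_t\phi-\bu_\ep\cdot\nabla\phi,
\end{align}
with the commutator $C_\ep=\sum_{i,j}[u_\ep^j,\mathcal R_{ij}](\zeta\vr_\ep u_\ep^i)$.

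\emph{2. The sequence $(G_\ep)$ is weakly precompact and $x$-equicontinuous in $L^1(Q)$.} This is clear for $E_\ep$ and $\partial_t\phi$. It holds for $\bu_\ep\cdot\nabla\phi$ because $\nabla\phi$ is a fixed element of $L^2(Q)$. The commutator $C_\ep$ is bounded in $L^2L^{12/11}$.

To prove its equicontinuity we extend $\bu_\ep$ by zero and split it into its spatial mollification at scale $\delta$ and a remainder. The remainder has norm at most $c\delta^{1/10}$ in $L^2L^5$. As $\vr_\ep\bu_\ep$ is bounded in $L^\infty L^{4/3}$, its contribution to $C_\ep$ has norm at most $c\delta^{1/10}$ in $L^2L^{20/19}$. For the mollified part we use Calder\'on's estimate \cite{Ca},
\[
\|\nabla[v,\mathcal R_{ij}]m\|_{L^{4/3}(\R^3)}\leq c\|\nabla v\|_{L^\infty(\R^3)}\|m\|_{L^{4/3}(\R^3)} .
\]
It shows that the contribution of this part is bounded in $L^2W^{1,4/3}$ for every fixed $\delta$. This proves the assertion. We may assume that $G_\ep\rightharpoonup G$ in $L^1(Q)$.

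\emph{3. Truncation.} Let $0<\delta<1$, $\Theta(z)=\delta\tanh(z/\delta)$ and $\xi=\chi\,\Theta(z_\ep)$. The function $\xi$ is bounded and has compact support, $\nabla\xi\in L^2(Q)$ and $\partial_t\xi\in L^1(Q)$. So we may test \eqref{eq:ren1} with it:
\begin{align*}
\int_Qf(\vr_\ep)(\partial_t\xi+\bu_\ep\cdot\nabla\xi)\dxt&=\int_Q\xi\,\big(\vr_\ep f'(\vr_\ep)-f(\vr_\ep)\big)\Div\bu_\ep\dxt\\
&\quad+\ep\int_Q\Big(\xi f''(\vr_\ep)|\nabla\vr_\ep|^2+f'(\vr_\ep)\nabla\vr_\ep\cdot\nabla\xi\Big)\dxt .
\end{align*}
As $|\Theta|\leq\delta$ and $|\Theta'|\leq1$, the right-hand side is at most $c(\delta+\sqrt\ep)$ in modulus. On the left we insert \eqref{eq:z} and obtain
\[
\Big|\int_Q\chi\,f(\vr_\ep)\,\Theta'(z_\ep)\,(F_\ep+G_\ep)\dxt\Big|\leq c\,(\delta+\sqrt\ep),
\]
with $c$ independent of $\delta$ and $\ep$. For fixed $\delta$ we have $\Theta'(z_\ep)\to1$ in measure, and $F_\ep+G_\ep$ is equi-integrable. Letting $\ep\to0$ and then $\delta\to0$, we conclude that
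\[
\int_Q\chi f(\vr_\ep)(F_\ep+G_\ep)\dxt\to0 .
\]
By Step 2 and Lemma \ref{lem:prod}, this means that $\int_Q\chi f(\vr_\ep)F_\ep\dxt\to-\int_Q\chi\langle f\rangle G\dxt$. The same argument applies with $f=1$ and with $\chi$ replaced by any smooth multiple of it. This shows $\chi G=-\chi F$ and completes the proof.
\end{proof}

\subsection{Compactness}

\begin{proposition}\label{prop:strong}
We have $\vr_\ep\to\vr$ in $L^\beta(Q)$.
\end{proposition}

\begin{proof}
We measure the oscillations by $y=\langle s\log s\rangle-\vr\log\vr$, which belongs to $L^2(Q)$ by Proposition \ref{prop:higher}. On $\{\vr=0\}$ the Young measure is concentrated at zero and $y=0$. Elsewhere we use the inequality $s\log(s/r)-s+r\geq(\sqrt s-\sqrt r)^2$. In both cases
\begin{align}\label{eq:y}
y\geq\big\langle(\sqrt s-\sqrt\vr)^2\big\rangle .
\end{align}
So it suffices to show that $y=0$ a.e. in $\{\vr>0\}$.

\emph{1. The evolution of $y$.} Let $0\leq\varphi\in C_c^\infty([0,T)\times\R^3)$. We use \eqref{eq:ren1} with $f(s)=s\log s$ at the Galerkin level. By \eqref{eq:e1} and \eqref{eq:e2}, the $L^1(Q)$-norm of $\ep\nabla f(\vr^N)$ is at most $c\sqrt\ep$. Letting $N\to\infty$ we get
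\begin{align*}
\int_Q\Big(\vr_\ep\log\vr_\ep\,(\partial_t\varphi+\bu_\ep\cdot\nabla\varphi)&-\varphi\,\vr_\ep\Div\bu_\ep\Big)\dxt\\
&+\int_\Omega\vr_{0,\ep}\log\vr_{0,\ep}\,\varphi(0)\dx\geq-c(\varphi)\sqrt\ep .
\end{align*}
Since $\vr_\ep\log\vr_\ep$ is bounded in $L^{5/2}(Q)$, Proposition \ref{prop:flux} and a truncation show that $\vr_\ep\log\vr_\ep\,\bu_\ep\rightharpoonup\langle s\log s\rangle\bu$. Let $\overline{\vr\Div\bu}$ be the weak limit of $\vr_\ep\Div\bu_\ep$ in $L^2(Q)$.

We extend all functions by zero outside $\Omega$. For $-1<t<0$ we put $\vr=\vr_0$ and extend $\bu$, $y$ and $\overline{\vr\Div\bu}$ by zero. Then the continuity equation holds in $(-1,T)\times\R^3$. By Lemma \ref{lem:DL} and approximation, so does
\[
\partial_t(\vr\log\vr)+\Div(\vr\log\vr\,\bu)+\vr\Div\bu=0 .
\]
Subtracting, we find
\begin{align}\label{eq:yeq}
\partial_ty+\Div(y\bu)\leq g:=\vr\Div\bu-\overline{\vr\Div\bu}\qquad\text{in }\mathcal D'((-1,T)\times\R^3).
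\end{align}

\emph{2. A pointwise bound for $g$.} By the definition of $F_\ep$ we have
\[
\Div\bu_\ep=\frac{F_\ep+R\vr_\ep\vt_\ep}{\nu(\vr_\ep)} .
\]
The functions $s^j/\nu(s)$, $j=0,1,2$, are bounded. So Proposition \ref{prop:flux} yields
\[
\Div\bu=\langle d\rangle,\qquad\overline{\vr\Div\bu}=\langle s\,d\rangle,\qquad\text{where }d(s)=\frac{F+Rs\theta}{\nu(s)} .
\]
Since $\langle s\rangle=\vr$, we obtain $g=-\big\langle(s-\vr)(d(s)-d(\vr))\big\rangle$. By \eqref{eq:eta} we have $|d(s)|+|s\,d'(s)|\leq c(|F|+\theta)$. We use the bound for $d'$ if $r/2\leq s\leq2r$ and the bound for $d$ otherwise. This gives, for $s\neq r$,
\[
|s-r|\,|d(s)-d(r)|\leq c(|F|+\theta)\frac{(s-r)^2}{s+r}\leq c(|F|+\theta)(\sqrt s-\sqrt r)^2 .
\]
In view of \eqref{eq:y} we conclude that
\begin{align}\label{eq:g}
g\leq\lambda y\quad\text{a.e. in }Q,\qquad\lambda=c(|F|+\theta)\in L^1(Q).
\end{align}

\emph{3. Renormalisation.} Let $\alpha>0$. Since $1/s$ is not integrable at zero, there is a smooth non-decreasing function $\ell:[0,\infty)\to[0,1]$ with $\ell(0)=0$, $\ell=1$ on $[\alpha,\infty)$ and $s\ell'(s)\leq\alpha$. Fix a smooth non-increasing function $\omega$ with $\omega=1$ on $[0,1]$ and $\omega=0$ on $[2,\infty)$. For $M\geq1$ we apply Lemma \ref{lem:DL} to \eqref{eq:yeq} with
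\[
\Gamma(r,y)=r\,\omega(r/M)\,\ell(y).
\]
We have $0\leq y\Gamma_y\leq2M\alpha$ and $|\Gamma-r\Gamma_r|\leq c\,r\mathbf 1_{\{r\geq M\}}$. Moreover, $\Gamma(\vr,y)=0$ for $t<0$. Using \eqref{eq:g}, we obtain for a.e. $t$
\[
\int_\Omega\Gamma(\vr,y)(t)\dx\leq2M\alpha\int_Q\big(\lambda+|\Div\bu|\big)\dxt+c\int_{Q\cap\{\vr\geq M\}}\vr|\Div\bu|\dxt .
\]
We let first $\alpha\to0$ and then $M\to\infty$. The right-hand side tends to zero, so that $\vr\,\mathbf 1_{\{y>0\}}=0$ a.e. in $Q$. Hence $\vr_\ep\to\vr$ in measure, and the claim follows from Proposition \ref{prop:higher}.
\end{proof}

By Proposition \ref{prop:strong} we have $\sqrt{\eta(\vr_\ep)}\to\sqrt{\eta(\vr)}$ in $L^2(Q)$. Thus $\sqrt{\eta(\vr_\ep)}\Div\bu_\ep\rightharpoonup\sqrt{\eta(\vr)}\Div\bu$ in $L^2(Q)$ and $\bS_\ep\rightharpoonup\bS$ in $L^1(Q)$. Similarly, $p_\ep\rightharpoonup R\vr\theta$ in $L^{4/3}(Q)$. Passing to the limit in \eqref{eq:mom}, we obtain Definition \ref{def:weak}(c) with $p=R\vr\theta$.

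\section{Thermal energy}\label{sec:temp}

\subsection{Compactness}
We return to the Galerkin solutions, for which \eqref{eq:ren2} is available. The weak topologies used above are metrisable on bounded sets. So there is a diagonal sequence $(\vr_n,\bu_n,\vt_n)$ of solutions to \eqref{eq:g1}--\eqref{eq:g3}, with $\ep_n\to0$ and $N_n\to\infty$, such that
\begin{align}\label{eq:diag}
\begin{aligned}
\vr_n&\to\vr&&\text{in }L^\beta(Q),&\qquad\bu_n&\rightharpoonup\bu&&\text{in }L^2W_0^{1,2},\\
\vt_n&\rightharpoonup\theta&&\text{in }L^{4/3}W^{1,4/3},&\qquad\vr_n|\bu_n|^2&\rightharpoonup\vr|\bu|^2&&\text{in }L^{12/11}(Q).
\end{aligned}
\end{align}

\begin{lemma}\label{lem:theta}
Along a subsequence, $\vt_n\to\theta$ a.e. in $\{\vr>0\}$.
\end{lemma}

\begin{proof}
Let $H(s)=s/(1+s)$, and let $\overline H$ and $\overline{H^2}$ be the weak limits of $H(\vt_n)$ and $H(\vt_n)^2$. For this $H$ we have $|K_h(s)|\leq c(1+s)^a$ and $|h'(s)|\kappa(s)\leq c(1+s)^{a-2}$. So \eqref{eq:ren2} and Theorem \ref{thm:apriori} bound $\partial_t((\ep_n+\vr_n)H(\vt_n))$ in $L^1W^{-4,2}$. The sequence $H(\vt_n)$ is bounded in $L^\infty(Q)\cap L^{4/3}W^{1,4/3}$, and hence $x$-equicontinuous in $L^2(Q)$. Lemma \ref{lem:prod} and the strong convergence of $\vr_n$ give $\vr\,\overline{H^2}=\vr\,\overline H^2$. Thus $H(\vt_n)$ converges in $L^2(\{\vr>0\})$. As $H$ is strictly increasing, the claim follows from \eqref{eq:diag}.
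\end{proof}

By Fatou's lemma and Corollary \ref{cor:apriori} we obtain, with $\sigma=\min\{\vr,1\}$,
\begin{align}\label{eq:limbounds}
\vr\theta\in L^\infty L^1\cap L^2L^{6/5},\qquad\vr\log\theta\in L^\infty L^1,\qquad\sigma\theta\in L^{a+2/3}(Q).
\end{align}
In particular, $p|\Div\bu|\leq c\,\sigma\theta\sqrt{\nu(\vr)}\,|\Div\bu|$ is integrable. Since $\vr_n\vt_n\rightharpoonup\vr\theta$ and $\ep_n\vt_n\to0$ in $L^{4/3}(Q)$, we can also pass to the limit in \eqref{eq:tot}. This gives Definition \ref{def:weak}(e) with $\theta$ in place of $\vt$.

\subsection{Conclusion}
It remains to prove the thermal energy inequality. We do not know that $\vt_n$ converges on the vacuum set. Following \cite{Fe}, we truncate the heat flux and use its limit to define the temperature there.

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{1. The truncated inequality.} Let $h_k(s)=\omega(s/k)$, with $\omega$ as in the proof of Proposition \ref{prop:strong}. Let $H_k$ and $K_k$ be the primitives of $h_k$ and $h_k\kappa$ which vanish at zero. We test \eqref{eq:ren2} with a function $\varphi$ as in Definition \ref{def:weak}(d) and drop the term containing $h_k'\leq0$.

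By \eqref{eq:diag} and Lemma \ref{lem:theta} we have
\[
(\ep_n+\vr_n)H_k(\vt_n)\to\vr H_k(\theta),\qquad h_k(\vt_n)p_n\to h_k(\theta)p\qquad\text{in }L^2(Q).
\]
Hence $H_k(\vt_n)\bJ_n\rightharpoonup\vr H_k(\theta)\bu$ in $L^1(Q)$. The initial term converges because $\vt_{0,\ep}\to\vt_0$ in measure on $\{\vr_0>0\}$. Let $\overline{K_k}$ be the weak-$*$ limit of $K_k(\vt_n)$ in $L^\infty(Q)$. It is non-decreasing in $k$ and equals $K_k(\theta)$ on $\{\vr>0\}$.

For the viscous heating we write $\bS_n:\nabla\bu_n=|\bZ_n|^2$, where
\[
\bZ_n=\Big(\sqrt{\mu/2}\,\big(\nabla\bu_n+\nabla\bu_n^T-\tfrac23\Div\bu_n\,\bI\big),\ \sqrt{\eta(\vr_n)}\Div\bu_n\Big).
\]
We have $\bZ_n\rightharpoonup\bZ$ in $L^2(Q)$, with $|\bZ|^2=\bS:\nabla\bu$, and
\[
h_k(\vt_n)|\bZ_n|^2\geq2\bZ_n\cdot\bZ-|\bZ|^2-2|\bZ_n||\bZ|\mathbf 1_{\{\vt_n>k\}} .
\]
Since $|\{\vt_n>k\}|\leq c/k$, the $L^1(Q)$-norm of the last term is bounded by a number $o_k$ which does not depend on $n$ and tends to zero as $k\to\infty$. Altogether,
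\begin{align}\label{eq:trunc}
\begin{aligned}
\int_Q\Big(\vr H_k(\theta)(\partial_t\varphi+\bu\cdot\nabla\varphi)&+\overline{K_k}\,\Delta\varphi+\big(\bS:\nabla\bu-h_k(\theta)p\Div\bu\big)\varphi\Big)\dxt\\
&+\int_\Omega\vr_0H_k(\vt_0)\varphi(0)\dx\leq o_k\|\varphi\|_{L^\infty}.
\end{aligned}
\end{align}

\emph{2. The sequence $(\overline{K_k})$ is bounded in $L^1(Q)$.} As $\vr$ has constant positive mass and belongs to $L^\infty L^2$, there is $\delta>0$ with $|\{\vr(t)\geq2\delta\}|\geq2\delta$ for all $t$. Let $\Phi(t)$ be the solution of mean zero to
\[
\Delta\Phi=\omega(\vr/\delta)-\big(\omega(\vr/\delta)\big)_\Omega\quad\text{in }\Omega,\qquad\partial_{\mathbf n}\Phi=0\quad\text{on }\partial\Omega .
\]
Then $\Delta\Phi\geq2\delta/|\Omega|$ on $\{\vr\leq\delta\}$ and $\Delta\Phi\geq-1$ everywhere. By elliptic regularity $\Phi\in L^\infty W^{2,4}$, so that $\Phi$ and $\nabla\Phi$ are bounded. By Lemma \ref{lem:DL} the time derivative of $\omega(\vr/\delta)$ belongs to $L^2(0,T;W^{1,2}(\Omega)^*)$. Hence $\partial_t\Phi\in L^2W^{1,2}\subset L^2L^6$.

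Let $\psi\in C_c^\infty([0,T))$ be non-increasing with $\psi(0)=1$. We take $\varphi=\psi\,(\Phi+\|\Phi\|_{L^\infty(Q)})$ in \eqref{eq:trunc}. This is justified by applying $P_s$ to $\Phi$ and mollifying in time, which preserves the sign of $\varphi$ and the boundary condition. The viscous heating and the initial term are non-negative. So \eqref{eq:limbounds} gives
\begin{align*}
\int_Q\psi\,\overline{K_k}\,\Delta\Phi\dxt&\leq c\big(o_k+\|\vr\theta\|_{L^\infty L^1}+\|p\Div\bu\|_{L^1(Q)}\big)\\
&\quad+c\,\|\vr\theta\|_{L^2L^{6/5}}\big(\|\partial_t\Phi\|_{L^2L^6}+\|\bu\|_{L^2L^6}\big)\leq c,
\end{align*}
uniformly in $k$ and $\psi$. Letting $\psi\to1$ we obtain
\[
\frac{2\delta}{|\Omega|}\int_{\{\vr\leq\delta\}}\overline{K_k}\dxt\leq c+\int_{\{\vr>\delta\}}K(\theta)\dxt .
\]
The last integral is finite by \eqref{eq:limbounds}, because $a+\frac23>b+1$. This proves the assertion.

\emph{3. The limit $k\to\infty$.} By monotone convergence, $\overline{K_k}$ converges in $L^1(Q)$. We define
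\[
\vt=K^{-1}\Big(\lim_{k\to\infty}\overline{K_k}\Big).
\]
Then $K(\vt)\in L^1(Q)$, and $\vt=\theta$ a.e. in $\{\vr>0\}$. So $\vr\vt=\vr\theta$, and parts (a), (b), (c) and (e) of Definition \ref{def:weak} hold. Part (d) follows from \eqref{eq:trunc} by dominated convergence. The bound for $\vr\log\vt$ is contained in \eqref{eq:limbounds}.
\end{proof}

\subsection{The entropy inequality}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
We pass to the limit in \eqref{eq:ent} along the sequence from \eqref{eq:diag}. By Theorem \ref{thm:apriori}, the terms $\ep_n\log\vt_n$ and $\ep_n(\mathsf s_n-R)\nabla\vr_n$ tend to zero in $L^1(Q)$.

We have $\vr_n\mathsf s_n\to\vr\mathsf s$ in measure. On $\{\vr>0\}$ this follows from Lemma \ref{lem:theta}, and on $\{\vr=0\}$ from the bound for $\log\vt_n$ in $L^2(Q)$. Both $\vr_n\mathsf s_n$ and $\vr_n\mathsf s_n\bu_n$ are bounded in $L^{12/11}(Q)$, since $\log\vt_n$ is bounded in $L^2L^6$ and $\vr_n\log\vr_n$ is bounded in $L^\infty L^{3/2}$. By Egorov's theorem their weak limits are $\vr\mathsf s$ and $\vr\mathsf s\bu$.

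Next, $|L(s)|\leq c(|\log s|+s^b)$ and $a>b$. So $L(\vt_n)$ is bounded in $L^r(Q)$ for some $r>1$. Its weak limit $\mathcal L$ equals $L(\vt)$ on $\{\vr>0\}$.

Finally, $\Sigma_n$ is the squared modulus of the pair
\[
\big(\vt_n^{-1/2}\bZ_n,\ \kappa(\vt_n)^{1/2}\vt_n^{-1}\nabla\vt_n\big),
\]
which is bounded in $L^2(Q)$. On $\{\vr>0\}$ the scalar factors converge a.e., while $\bZ_n$ and $\nabla\vt_n$ converge weakly. So on this set the pair converges weakly in $L^2$ to $(\theta^{-1/2}\bZ,\kappa(\theta)^{1/2}\theta^{-1}\nabla\theta)$. The claim follows from $\Sigma_n\geq0$ and weak lower semicontinuity.
\end{proof}

\end{document}
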